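\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{Rational curves of large degree on cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

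\begin{abstract}
The smooth rational curves of degree $e$ on a smooth complex cubic threefold form an irreducible variety of dimension $2e$, which maps to the intermediate Jacobian. We prove that this variety is of general type when $e\geq 112$. In particular the general fiber of the Abel--Jacobi map is not rationally connected, which answers a question of de Jong, Harris, Roth, and Starr for every smooth cubic threefold. The proof uses the splitting types of two tangent bundles to constrain the singular fibers of a ruled surface in the cubic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset \PP^4$ be a smooth cubic threefold over $\CC$, and let $R_e$ be the variety parametrizing smooth rational curves of degree $e$ on $X$. It is irreducible of dimension $2e$ \cite{CS}. There is an \emph{Abel--Jacobi map}
\[
\alpha_e\colon R_e\to J(X)
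\]
to the intermediate Jacobian of $X$, an abelian variety of dimension $5$. For $e\geq 4$ this map is dominant with irreducible general fiber \cite[Section~1]{HRS}. For divisors of large degree on a curve, the fibers of the Abel--Jacobi map are projective spaces. De Jong, Harris, Roth, and Starr asked whether rational curves on a threefold behave similarly (see \cite[Section~1]{HRS} and the introduction of \cite{Voisin15}).

\begin{question}\label{q:main}
Is the general fiber of $\alpha_e$ rationally connected for all large $e$? Equivalently, is $J(X)$ the maximal rationally connected quotient of $R_e$?
\end{question}

For $e\leq 5$ the map $\alpha_e$ is the maximal rationally connected fibration of $R_e$ \cite{HRS}, and the analogue of Question~\ref{q:main} for an intersection of two quadrics in $\PP^5$ has a positive answer \cite{Castravet}. In Theorem~\ref{thm:main} we show that the answer for cubic threefolds is negative.

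Let $M$ be a smooth projective variety birational to $R_e$ such that the map from $M$ to the Chow variety of curves in $\PP^4$ is a morphism. We call $M$ a \emph{model} of $R_e$. Let $L$ be the pullback to $M$ of the hyperplane class of the Chow variety, that is, the class of the divisor of curves meeting a general plane. It is big and basepoint-free. Define
\begin{equation}\label{eq:eps}
\varepsilon(e)=2-\frac1e-\frac{8e+5}{5e-2}-\frac{e+10}{5e}\cdot\frac{5e+6}{3e-8}.
\end{equation}
The three subtracted terms decrease with $e$, and at $e=112$ they are less than $0.00893$, $1.61470$, and $0.37594$ respectively. Hence $\varepsilon(e)>0$ for $e\geq 112$. The limit of $\varepsilon(e)$ is $1/15$.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth cubic threefold and let $e\geq 112$. Then $R_e$ is of general type. More precisely, every model $M$ of $R_e$ satisfies $\vol(K_M)\geq \varepsilon(e)^{2e}L^{2e}$.
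\end{theorem}

A variety of general type is not uniruled, and the general fiber of any fibration on it is again of general type. We therefore obtain the following.

\begin{coro}
For $e\geq 112$ the general fiber of $\alpha_e$ is a variety of general type of dimension $2e-5$. The maximal rationally connected quotient of $R_e$ is $R_e$ itself.
\end{coro}

\subsection{Constraints on ruled surfaces}
A complete curve $B$ in a model of $R_e$ sweeps out a ruled surface in $X$, with hyperplane class $H$. Suppose that every singular fiber has two components, and that $\delta_i$ of these fibers have degrees $i$ and $e-i$, where $i\leq e/2$. The formula of Starr \cite{Starr} for the canonical class of the Kontsevich space then assigns to $B$ the number
\begin{equation}\label{eq:starr}
\Bigl(2-\frac1e\Bigr)H^2+\sum_i\Bigl(\frac{i(e-i)}{e}-2\Bigr)\delta_i .
\end{equation}
For large $e$ the main negative term is $-\delta_1$. So one wants to show that the surface cannot have as many as $2H^2$ fibers containing a line. Such a bound comes from the splitting type of $T_{\PP^4}$: if this bundle is balanced on the general fiber, then $\delta_1$ is at most about $\frac53H^2$ (see Example~\ref{ex:warmup}).

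This does not suffice to prove Theorem~\ref{thm:main}. The Kontsevich space of $X$ is reducible and singular, so the canonical class of a smooth model may be smaller than \eqref{eq:starr} predicts. The loss is supported on fibers whose deformations are obstructed. We bound it by a second constraint, which comes from the splitting type of $T_X$.

\subsection{Main ideas of the proof of Theorem~\ref{thm:main}}
We do not study the singularities of the Kontsevich space directly. Instead we take an arbitrary model $M$ and a general complete intersection curve $B\subset M$. The normal bundle of $B$ maps to the direct image of a logarithmic normal sheaf of the associated ruled surface $\pi\colon S\to B$. This gives a lower bound for $K_M\cdot B$, in which the loss is the length of $R^1\pi_*$ of the pullback of $T_X$.

That length is minus the Euler characteristic of a quotient of the pullback of $T_X$ supported on fibers. We apply an inequality of Bogomolov type to the kernel of such a quotient, and also to the pullback of $T_{\PP^4}(-1)$. A linear combination of the resulting inequalities absorbs the loss fiber by fiber, and gives $K_M\cdot B\geq \varepsilon(e)L\cdot B$. Since this holds on every model, the existence of log canonical models turns it into a bound on the volume.

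\subsection{Future directions}

\subsubsection{Curves of intermediate degree}
Our argument says nothing about the range $6\leq e\leq 111$, and there is no reason to think that $112$ is optimal. What is the least $e$ for which the general fiber of $\alpha_e$ is not rationally connected?

\subsubsection{Other Fano threefolds}
The inequalities of Section~\ref{sec:surfaces} depend mainly on Chern characters and on which twists of $T_X$ and $\Omega_X$ are globally generated. For which Fano threefolds of Picard number one do the very free rational curves of large degree form varieties of general type?

\subsection{History}
The Abel--Jacobi map for curves of low degree on a cubic threefold was studied by Markushevich--Tikhomirov \cite{MT}, Iliev--Markushevich \cite{IM}, Harris--Roth--Starr \cite{HRS}, and Voisin \cite{Voisin13}. Voisin \cite{Voisin15} showed that the analogue of Question~\ref{q:main} fails for the desingularization of a very general quartic double solid with seven nodes. There \emph{no} family of one-cycles surjects onto the intermediate Jacobian with rationally connected general fiber. That obstruction cannot apply to cubic threefolds, which do carry such families.

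In higher dimension, Starr \cite{Starr} proved that the Kontsevich stack of a general hypersurface of degree $d$ in $\PP^n$ has canonical singularities when $d+e\leq n$, and showed that its canonical class is often big. De Jong and Starr \cite{dJS} proved non-uniruledness for curves of odd degree $e\geq5$ on a general cubic fourfold. Beheshti \cite{Beheshti} proved it for the sweeping components on smooth hypersurfaces with $(n+1)/2\leq d\leq n-3$. None of these results covers the cubic threefold.

The idea of studying curves in $R_e$ through the normal sheaf of a ruled surface is due to Beheshti--Starr \cite{BS} and Beheshti \cite{Beheshti}. Bogomolov inequalities were used to bound numbers of singular fibers by Moriwaki \cite{Moriwaki} and Stankova \cite{Stankova}.

\subsection{Conventions}
We work over $\CC$. A vector bundle $\cG$ on $\PP^1$ is \emph{balanced} if the degrees of its summands differ by at most one, or equivalently if $H^1(\End\cG)=0$. It is \emph{perfectly balanced} if these degrees are equal. The degree of a coherent sheaf on a smooth curve includes the length of its torsion. For a sheaf $\cG$ of rank $r>0$ on a smooth projective surface we put
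\[
\Delta(\cG)=\frac{c_1(\cG)^2}{2r}-\ch_2(\cG).
\]

\section{Splitting types on a general rational curve}\label{sec:splitting}

This section determines the two splitting types that we need.

\begin{proposition}\label{prop:balanced}
For $e\geq 2$, both $T_X$ and $T_{\PP^4}$ are balanced on a general member of $R_e$.
\end{proposition}

We check this in degree at most $4$ and then degenerate. We first recall two known results.

\begin{theorem}[Coskun--Starr \cite{CS}]\label{thm:CS}
For $e\geq2$ the Kontsevich space $\overline{M}_{0,0}(X,e)$ has exactly two irreducible components, both of dimension $2e$. One is the closure of $R_e$, and the other parametrizes covers of lines.
\end{theorem}

\begin{theorem}[Shen \cite{Shen}]\label{thm:shen}
On a smooth Fano threefold of Picard number one other than $\PP^3$, the general member of any component of the space of very free rational curves has balanced normal bundle.
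\end{theorem}

\begin{lemma}\label{lem:low}
Let $C$ be a general member of $R_k$.
\begin{enumerate}
\item For $2\leq k\leq 4$ we have $T_X|_C\simeq \cO(2)\oplus\cO(k-1)^{2}$.
\item For $1\leq k\leq4$ we have $T_{\PP^4}(-1)|_C\simeq \cO(1)^k\oplus\cO^{4-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p,q\in X$ be general. The line through them meets $X$ in a third point, which lies on a line $\ell\subset X$. The plane spanned by $p$, $q$, and $\ell$ meets $X$ in $\ell$ and a conic through $p$ and $q$. This conic is smooth, because the chains of two lines starting at $p$ sweep out only a surface. So a general conic is very free \cite[Section~II.3]{Kollar}.

Attaching $k-2$ general lines to such a conic gives a stable map $\varphi$ with $H^1(\varphi^*T_X(-p-q))=0$. By Theorem~\ref{thm:CS} and semicontinuity, a general member $C$ of $R_k$ is very free for $k\geq2$. Its normal bundle has degree $2k-2$, so $N_{C/X}\simeq\cO(k-1)^2$ by Theorem~\ref{thm:shen}. For $k\leq4$ we have $\Ext^1(\cO(k-1),\cO(2))=0$, so the normal sequence splits. This proves (1).

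For (2), the Euler sequence reduces us to showing that $C$ spans a $\PP^k$. This is automatic for $k\leq 3$. For $k=4$ we have $N_{C/X}\simeq\cO(3)^2$, so $C$ passes through four general points of $X$. If $C$ lay in a hyperplane, it would therefore lie in a smooth cubic surface, where smooth rational quartics move in dimension $3$. This would give $\dim R_4\leq 4+3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
By Lemma~\ref{lem:low} we may assume $e\geq5$. Write $e=k+3a$ with $2\leq k\leq4$. Choose general curves $C'\in R_3$ and $C''\in R_k$ through a general point of $X$. Glue $C''$ and $a$ copies of $C'$ into a stable map $\varphi$ of genus zero and degree $e$. By Lemma~\ref{lem:low}, the bundle $\End(\varphi^*T_X)$ is trivial on each copy of $C'$ and has no $H^1$ on $C''$. Hence $H^1(\End(\varphi^*T_X))=0$. The map $\varphi$ is not a cover of a line, so it lies in the closure of $R_e$. By semicontinuity $T_X$ is balanced on a general member of $R_e$.

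For $T_{\PP^4}$ we argue in the same way, writing $e=k+4a$ with $1\leq k\leq4$ and taking $C'\in R_4$. Since $R_e$ is irreducible, the two conditions hold simultaneously on a dense open set.
\end{proof}

\section{Constraints on ruled surfaces}\label{sec:surfaces}

A special case shows how a splitting type can bound the number of singular fibers.

\begin{example}\label{ex:warmup}
Let $P$ be a $\PP^1$-bundle over a curve. Suppose that five sections of a divisor $H_P$ define a rational map $P\dashrightarrow X$ whose base scheme consists of $\delta$ reduced points. On the blowup of these points the hyperplane class $H$ has $H^2=H_P^2-\delta$, and each exceptional curve maps to a line. The kernel $\cG$ of $\cO_P^5\to\cO_P(H_P)$ has rank $4$ and $\Delta(\cG)=\frac58H_P^2-\delta$. If $T_{\PP^4}$ is perfectly balanced on the general fiber, then so is $\cG$, and Bogomolov's inequality gives $\Delta(\cG)\geq0$. Thus $\delta\leq\frac53H^2$.
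\end{example}

In general we must allow arbitrary singular fibers and arbitrary $e$.

\begin{defn}\label{def:ruled}
A \emph{ruled surface of degree $e$ in $X$} consists of a smooth projective surface $S$, a morphism $\pi\colon S\to B$ onto a smooth curve with general fiber $F\simeq\PP^1$, and a morphism $f\colon S\to X$ with two-dimensional image, such that:
\begin{enumerate}
\item $f$ embeds $F$ as a curve of degree $e$ on which $T_X$ and $T_{\PP^4}$ are balanced; and
\item $f$ does not contract any $(-1)$-curve contained in a fiber of $\pi$.
\end{enumerate}
Write $g$ for the genus of $B$, $H$ for the pullback to $S$ of the hyperplane class, and $\Phi$ for the reduced union of the singular fibers. The divisor $\Phi$ has simple normal crossings. Set
\[
T=f^*T_X,\qquad \Theta=T_S(-\log\Phi),\qquad N=T/\Theta .
\]
\end{defn}

The rest of this section is devoted to the following inequality.

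\begin{theorem}\label{thm:surface}
A ruled surface of degree $e\geq112$ in $X$ satisfies
\[
2g-2-\deg\pi_*N\;\geq\;\varepsilon(e)H^2 .
\]
\end{theorem}

Here is an outline. Lemma~\ref{lem:RR} bounds the left side by $(2-\frac1e)H^2$ plus a sum of local terms, one for each fiber. Some local terms are negative. Lemma~\ref{lem:bogomolov} is a form of Bogomolov's inequality with local corrections, which we apply to $T_{\PP^4}(-1)$ in Lemma~\ref{lem:simple} and to a subsheaf of $T$ in Lemma~\ref{lem:tangent}. In Section~\ref{sec:combine} we add suitable multiples of these two inequalities and check that every local term becomes nonnegative.

\subsection{The normal sheaf}
Fix a ruled surface of degree $e\geq112$ in $X$. A birational morphism $\sigma\colon S\to P$ over $B$ onto a $\PP^1$-bundle factors into blowups of points. Let $E_1,\dots,E_\delta$ be the total transforms on $S$ of the exceptional curves, so that $E_j^2=-1$ and $E_i\cdot E_j=0$ for $i\neq j$. Put $m_j=H\cdot E_j$.

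\begin{lemma}\label{lem:model}
One can choose $\sigma$ so that $1\leq m_j\leq e/2$ for all $j$.
\end{lemma}

\begin{proof}
A component $C$ of a singular fiber has $-K_S\cdot C=C^2+2\leq 1$, with equality only for $(-1)$-curves. Since $-K_S\cdot F=2$, the $(-1)$-curves in the fiber have total multiplicity at least $2$. As $H$ is nef, one of them has degree at most $e/2$. Contract it and repeat with the pushforward of $H$, which is again nef. This gives $m_j\leq e/2$. Each $E_j$ contains a $(-1)$-curve of $S$, so $m_j\geq1$ by Definition~\ref{def:ruled}(2).
\end{proof}

Fix such a $\sigma$ and write $K=K_{S/B}=\sigma^*K_{P/B}+\sum E_j$. We have $K_{P/B}^2=0$, and $\sigma_*H$ is numerically equivalent to $-\frac e2K_{P/B}$ plus a multiple of $F$. Hence $\sigma_*H\cdot K_{P/B}=-(\sigma_*H)^2/e$. Since $H=\sigma^*\sigma_*H-\sum m_jE_j$, this gives
\begin{equation}\label{eq:HK}
H\cdot K=-\frac{H^2}{e}+\sum_j\Bigl(m_j-\frac{m_j^2}{e}\Bigr).
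\end{equation}
For a coherent sheaf $\cG$ on $S$ put $d(\cG)=\deg\pi_*\cG-\deg R^1\pi_*\cG$. The Riemann--Roch theorem reads
\begin{equation}\label{eq:GRR}
d(\cG)=\ch_2(\cG)-\tfrac12c_1(\cG)\cdot K .
\end{equation}
If $\cG$ is supported on fibers then $d(\cG)=\chi(\cG)$. We also record that $c_1(T)=2H$ and $\ch_2(T)=-2H^2$.

For $b\in B$, let $F_b$ be the fiber over $b$ and let $I_b$ be the set of indices $j$ with $E_j$ in $F_b$. Put $\iota_b=1$ if $F_b$ is singular and $\iota_b=0$ otherwise. Since $T|_F$ is balanced of positive degree, the sheaf $R^1\pi_*T$ is torsion. Let $\rho_b$ be its length at $b$.

\begin{lemma}\label{lem:RR}
We have
\[
2g-2-\deg\pi_*N\;\geq\;\Bigl(2-\frac1e\Bigr)H^2+\sum_{b\in B}\Bigl(\sum_{j\in I_b}\Bigl(m_j-1-\frac{m_j^2}{e}\Bigr)-\iota_b-\rho_b\Bigr).
\]
\end{lemma}

\begin{proof}
The sheaf $R^1\pi_*N$ is a quotient of $R^1\pi_*T$, so
\[
\deg\pi_*N\leq d(T)-d(\Theta)+\sum_b\rho_b .
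\]
By \eqref{eq:GRR} we have $d(T)=-2H^2-H\cdot K$. From $\ch_2(T_S)=-\frac32\delta$ and $K_S\cdot K=-\delta-2(2g-2)$ we get $d(T_S)=-2\delta-(2g-2)$.

The quotient $T_S/\Theta$ is the direct sum of the sheaves $\cO_C(C)$ over the components $C$ of $\Phi$. For a smooth fiber the sum $\sum_C(C^2+1)$ over its components equals $1$, and each blowup lowers this sum by at least $1$. Hence $\chi(T_S/\Theta)\leq\sum_b\iota_b-\delta$, and so
\[
d(\Theta)\geq-(2g-2)-\delta-\sum_b\iota_b .
\]
Combining these statements with \eqref{eq:HK} proves the lemma.
\end{proof}

\subsection{Inequalities from splitting types}
For an integer $c$ with residue $\bar c\in\{0,\dots,r-1\}$ modulo $r$, define
\[
\phi_r(c)=\frac{\bar c\,(r-\bar c)}{2r}.
\]
This is the least value of $\frac12\sum_{i=1}^r(x_i-c/r)^2$ over integer vectors with $\sum x_i=c$. The maximum of $2\phi_r$ is $\omega_3=\frac23$ for $r=3$ and $\omega_4=1$ for $r=4$.

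\begin{lemma}\label{lem:bogomolov}
Let $\cG$ be a torsion-free sheaf on $S$ of rank $r\in\{3,4\}$, which restricts to $\cO(a+1)^k\oplus\cO(a)^{r-k}$ on the generic fiber, with $0\leq k<r$. Let $\cG^+\subset\cG$ be the saturated subsheaf extending $\cO(a+1)^k$, and put $W=c_1(\cG^+)-\frac kr c_1(\cG)$. Then
\[
\Delta(\cG)+\frac{W\cdot H}{e}\;\geq\;\sum_j\max\Bigl\{0,\ \phi_r\bigl(c_1(\cG)\cdot E_j\bigr)-\frac{\omega_rm_j}{e}\Bigr\}.
\]
\end{lemma}

\begin{proof}
The splitting on the generic fiber gives a filtration of $\cG$ whose $k$-th step is $\cG^+$ and whose graded pieces are torsion-free of rank one. Write their first Chern classes as $D_i+\frac1rc_1(\cG)$ for $1\leq i\leq r$, so that $\sum D_i=0$. A torsion-free sheaf of rank one has $\ch_2\leq\frac12c_1^2$. Therefore
\[
\Delta(\cG)\geq-\tfrac12\sum_iD_i^2 .
\]

The number $u_i=D_i\cdot F$ equals $1-k/r$ for $i\leq k$ and $-k/r$ for $i>k$. Thus $\sum u_iD_i=W$, and the vector $u=(u_i)$ has $|u|^2=k(r-k)/r\leq\omega_r$. The class $D_i-\frac{u_i}{e}H$ has degree zero on $F$, so it is numerically a combination of $F$ and the $E_j$. Hence its square is minus the sum of the squares of its degrees on the $E_j$. Writing $y_j=(D_i\cdot E_j)_{i}$, we obtain
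\[
-\tfrac12\sum_iD_i^2=\tfrac12\sum_j\Bigl|y_j-\frac{m_j}{e}u\Bigr|^2-\frac{W\cdot H}{e}+\frac{|u|^2}{2e^2}H^2 .
\]

The last term is nonnegative. Fix $j$, and put $\phi=\phi_r(c_1(\cG)\cdot E_j)$, $y=\sqrt{2\phi}$, and $x=m_j|u|/e$. Then $|y_j|\geq y$ and $xy\leq\omega_rm_j/e$. If $x\leq y$, then $\frac12|y_j-\frac{m_j}{e}u|^2\geq\frac12(y-x)^2\geq\phi-xy$. If $x>y$, then $\phi-xy\leq0$. In both cases the $j$-th summand is at least $\max\{0,\phi-\omega_rm_j/e\}$.
\end{proof}

Let $\delta_1$ be the number of indices $j$ with $m_j=1$. The next lemma is the general form of Example~\ref{ex:warmup}.

\begin{lemma}\label{lem:simple}
We have $\delta_1\leq\dfrac{5e+6}{3e-8}\,H^2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bogomolov} to $V=f^*T_{\PP^4}(-1)$, which has rank $4$, $c_1(V)=H$, and $\Delta(V)=\frac58H^2$. The quotient $V/V^+$ is globally generated, so $c_1(V^+)\cdot H\leq H^2$. Hence $W\cdot H\leq\frac34H^2$ (for $k=0$ we have $W=0$). Since $\phi_4(1)=\frac38$, we get
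\[
\Bigl(\frac58+\frac{3}{4e}\Bigr)H^2\geq\Bigl(\frac38-\frac1e\Bigr)\delta_1 .\qedhere
\]
\end{proof}

We now turn to $T$. We use that $\Omega_X(2)$ and $T_X(1)$ are globally generated. The first is a quotient of $\Omega_{\PP^4}(2)$. The second is generated by the ten fields $(\partial_iG)\partial_l-(\partial_lG)\partial_i$, where $G$ is an equation of $X$, because $X$ is smooth.

Suppose that for each $b\in B$ we are given a quotient $Q_b$ of $T$ supported on $F_b$, and that almost all $Q_b$ are zero. The class $\Gamma_b=c_1(Q_b)$ is that of an effective divisor in $F_b$, which we write as
\[
\Gamma_b=c_bF_b+\sum_{j\in I_b}\gamma_jE_j .
\]
Here the $\gamma_j$ are integers, possibly negative. The integer $c_b\geq0$ is the multiplicity of $\Gamma_b$ along the component of $F_b$ not contracted by $\sigma$. Define
\begin{equation}\label{eq:beta}
\beta=\frac{3e}{5e-2}\qquad\text{and}\qquad \psi(m,\gamma)=\frac{\gamma(\gamma+3)}{6}+\phi_3(2m+\gamma).
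\end{equation}

\begin{lemma}\label{lem:tangent}
For any such quotients $Q_b$ we have
\[
\frac{8e+5}{5e-2}\,H^2\;\geq\;\sum_{b\in B}\Bigl(-\beta\chi(Q_b)+(1-\beta)H\cdot\Gamma_b+\beta c_b+\beta\sum_{j\in I_b}\Bigl(\psi(m_j,\gamma_j)-\frac{2m_j}{3e}\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $Q=\bigoplus Q_b$ and $\Gamma=\sum\Gamma_b$, and let $\cG$ be the kernel of $T\to Q$. Then $c_1(\cG)=2H-\Gamma$, and \eqref{eq:GRR} gives $\ch_2(Q)=\chi(Q)+\frac12K\cdot\Gamma$. Hence
\[
\tfrac83H^2=\Delta(T)=\Delta(\cG)-\chi(Q)+\tfrac23H\cdot\Gamma-\tfrac12K\cdot\Gamma-\tfrac16\Gamma^2 .
\]
Moreover
\[
-\tfrac12K\cdot\Gamma-\tfrac16\Gamma^2=\sum_bc_b+\sum_j\frac{\gamma_j(\gamma_j+3)}{6},\qquad c_1(\cG)\cdot E_j=2m_j+\gamma_j .
\]

We apply Lemma~\ref{lem:bogomolov} to $\cG$, which agrees with $T$ on the generic fiber. If $k=1$, then $c_1(\cG^+)\cdot H\leq2H^2$, because $T$ embeds in a direct sum of copies of $\cO_S(2H)$. If $k=2$, then $(T/\cG^+)(H)$ is globally generated of rank one, so $c_1(\cG^+)\cdot H\leq3H^2$. If $k=0$, then $W=0$. In all cases $W\cdot H\leq\frac53H^2+\frac23H\cdot\Gamma$. Therefore
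\[
\Bigl(\frac83+\frac5{3e}\Bigr)H^2\geq-\chi(Q)+\frac23\Bigl(1-\frac1e\Bigr)H\cdot\Gamma+\sum_bc_b+\sum_j\Bigl(\psi(m_j,\gamma_j)-\frac{2m_j}{3e}\Bigr).
\]
Multiply by $\beta$, and note that $\frac23(1-\frac1e)\beta=1-\beta$.
\end{proof}

The following lemma supplies the quotient that we use at an obstructed fiber.

\begin{lemma}\label{lem:obstructed}
Suppose $\rho_b>0$. Then $T$ has a quotient $Q_b$ supported on $F_b$ such that:
\begin{enumerate}
\item $\chi(Q_b)=-\rho_b$;
\item $H\cdot\Gamma_b\geq\rho_b+1$; and
\item either $c_b\geq1$, or $m_j\geq2$ for some $j\in I_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R^1\pi_*\cO_S=0$ and $\pi$ has one-dimensional fibers, $R^1\pi_*$ vanishes on every sheaf that is generated by sections locally over $B$. Let $T'$ be the image of $\pi^*\pi_*T\to T$. Then $\pi_*T'=\pi_*T$ and $R^1\pi_*T'=0$. As $T|_F$ is globally generated, $T/T'$ is supported on finitely many fibers. Let $Q_b$ be its summand on $F_b$. The long exact sequence of direct images gives $h^0(Q_b)=0$ and $h^1(Q_b)=\rho_b$, which proves (1).

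The sheaf $Q_b(H)$ is nonzero and globally generated, so it has a section and no $H^1$. Thus $H\cdot\Gamma_b-\rho_b=\chi(Q_b(H))\geq1$, which proves (2).

Suppose that (3) fails. Since $m_j=1$ for all $j\in I_b$, near $F_b$ the line bundle $\cO_S(-H)$ differs from the canonical bundle $\omega_S$ by a pullback from $P$. As $R^1\sigma_*\omega_S=0$ and $Q_b$ is a quotient of $\cO_S(-H)^{10}$, we get $R^1\sigma_*Q_b=0$. Since $c_b=0$, the sheaf $\sigma_*Q_b$ has finite support. Hence $h^1(Q_b)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}\label{sec:combine}
We choose the quotients $Q_b$ according to three cases.
\begin{enumerate}
\item[(i)] If $\rho_b>0$, take $Q_b$ from Lemma~\ref{lem:obstructed}.
\item[(ii)] Suppose that $\rho_b=0$, that $F_b$ is singular, and that $m_j=1$ for all $j\in I_b$. Let $E_{j_0}$ be the first curve of $F_b$ contracted by $\sigma$. It is irreducible, and $f$ maps it isomorphically onto a line $\ell$. Take $Q_b=N_{\ell/X}$, viewed as a sheaf on $E_{j_0}$. It has rank $2$ and degree $0$ there, so $\chi(Q_b)=2$ and $\Gamma_b=2E_{j_0}$.
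\item[(iii)] In all other cases take $Q_b=0$.
\end{enumerate}

Put $\lambda=\frac15+\frac2e$, and let $\lambda_j=\lambda$ if $m_j=1$ and $\lambda_j=0$ otherwise. Define
\begin{align*}
w_j&=m_j-1-\frac{m_j^2}{e}+\lambda_j+\beta\Bigl(\psi(m_j,\gamma_j)-\frac{2m_j}{3e}\Bigr),\\
\Sigma_b&=\sum_{j\in I_b}w_j-\iota_b-\rho_b-\beta\chi(Q_b)+(1-\beta)H\cdot\Gamma_b+\beta c_b .
\end{align*}
Add the inequalities of Lemmas~\ref{lem:RR} and~\ref{lem:tangent} to $\lambda$ times that of Lemma~\ref{lem:simple}. By \eqref{eq:eps} the result is
\[
2g-2-\deg\pi_*N\;\geq\;\varepsilon(e)H^2+\sum_{b\in B}\Sigma_b .
\]
It remains to prove that $\Sigma_b\geq0$ for every $b$.

We first bound the $w_j$. We have $\psi(m,\gamma)\geq-\frac13$ for all integers $m$ and $\gamma$. Also $\psi(m,0)\geq0$, $\psi(2,0)=\frac13$, and $\psi(1,2)=2$. Since $e\geq112$, we have $\frac35<\beta<\frac58$ and
\begin{equation}\label{eq:elementary}
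\frac15+\frac1e\geq\frac{e+4}{5e-2}.
\end{equation}
If $m_j=1$, then \eqref{eq:elementary} gives
\[
w_j\geq\frac15+\frac1e-\frac{e+2}{5e-2}\geq0 .
\]
The function $m-1-m^2/e-2\beta m/(3e)$ is concave in $m$. Checking endpoints, it is at least $1-5/e$ for $2\leq m\leq e/2$, and at least $2-11/e$ for $3\leq m\leq e/2$. Consequently
\begin{align}
w_j&\geq1-\frac5e-\frac\beta3\geq\beta&&\text{if }m_j\geq2,\label{eq:wA}\\
w_j&\geq\min\Bigl\{1-\frac5e+\frac\beta3,\ 2-\frac{11}e\Bigr\}\geq1&&\text{if }m_j\geq2\text{ and }\gamma_j=0.\label{eq:wB}
\end{align}
In particular every $w_j$ is nonnegative.

In case (i), parts (1) and (2) of Lemma~\ref{lem:obstructed} give
\[
\Sigma_b=\sum_{j\in I_b}w_j-\iota_b+(1-\beta)(H\cdot\Gamma_b-\rho_b)+\beta c_b\;\geq\;\sum_{j\in I_b}w_j+\beta c_b-\beta .
\]
This is nonnegative by part (3) of that lemma and \eqref{eq:wA}.

In case (ii), we have $c_b=0$, $\gamma_{j_0}=2$, and $\chi(Q_b)=H\cdot\Gamma_b=2$. Thus $w_{j_0}=\frac15+\frac1e+2\beta-\frac{2\beta}{3e}$, and \eqref{eq:elementary} gives
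\[
\Sigma_b\geq w_{j_0}-1-2\beta+2(1-\beta)=\frac15+\frac1e-\frac{e+4}{5e-2}\geq0 .
\]

In case (iii), we have $\Sigma_b=\sum_{j\in I_b}w_j-\iota_b$, and $\gamma_j=0$ for all $j\in I_b$. If $F_b$ is smooth then $\Sigma_b=0$. Otherwise $m_j\geq2$ for some $j\in I_b$, and $\Sigma_b\geq0$ by \eqref{eq:wB}. \qed

\section{From ruled surfaces to the canonical class}\label{sec:canonical}

We now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:surface}. The link between them is the following proposition, which is proved in Section~\ref{sec:curves}.

\begin{proposition}\label{prop:generic}
Let $e\geq112$ and $n=2e$. For every model $M$ of $R_e$ and every nef $\QQ$-divisor $A$ on $M$ we have
\[
K_M\cdot A^{n-1}\geq\varepsilon(e)\,L\cdot A^{n-1}.
\]
\end{proposition}

To pass from intersection numbers to volumes we use the orthogonality of a Zariski decomposition, in the spirit of \cite{BDPP}. The decomposition comes from the following theorem.

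\begin{theorem}[{Birkar--Cascini--Hacon--McKernan \cite[Theorem~1.2]{BCHM}}]\label{thm:BCHM}
A projective klt pair $(M,D)$ with $K_M+D$ big has a log canonical model. That is, there is a birational map $M\dashrightarrow Y$ to a normal projective variety, whose inverse contracts no divisor, with the following property. On a common resolution $\mu\colon M'\to M$, $\nu\colon M'\to Y$ we have $\mu^*(K_M+D)=A+Z$, where $A$ is the pullback of an ample $\QQ$-divisor on $Y$ and $Z$ is effective and $\nu$-exceptional.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=2e$ and $\varepsilon=\varepsilon(e)$. Let $t>0$ be a rational number such that $K_M+tL$ is big. Since $L$ is basepoint-free, there is a klt pair $(M,D)$ with $D\sim_\QQ tL$. Take $\mu$, $\nu$, and $A$ as in Theorem~\ref{thm:BCHM}, with $M'$ smooth and projective. Then $\vol(K_M+tL)=A^n$. Every $\mu$-exceptional divisor is $\nu$-exceptional, and $\nu$-exceptional divisors have zero intersection with $A^{n-1}$. Hence
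\[
A^n=(K_{M'}+t\mu^*L)\cdot A^{n-1}.
\]
The variety $M'$ is a model of $R_e$. Proposition~\ref{prop:generic} and the Khovanskii--Teissier inequality \cite[Theorem~1.6.1]{Laz} give
\[
A^n\geq\varepsilon\,\mu^*L\cdot A^{n-1}\geq\varepsilon\,(L^n)^{1/n}(A^n)^{(n-1)/n}.
\]
Therefore $\vol(K_M+tL)\geq\varepsilon^nL^n$.

Let $t_0$ be the infimum of the numbers $t>0$ for which $K_M+tL$ is big. Such numbers exist because $L$ is big. By continuity of the volume \cite[Section~2.2.C]{Laz}, we have $\vol(K_M+t_0L)\geq\varepsilon^nL^n>0$. Bigness is an open condition, so $t_0=0$, and the theorem follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:generic}}\label{sec:curves}
By homogeneity and continuity we may assume that $A$ is very ample. Let $B\subset M$ be the intersection of $n-1$ general members of $|A|$, and let $g$ be its genus.

\begin{lemma}\label{lem:normal}
There is a ruled surface $\pi\colon S\to B$ of degree $e$ in $X$ with $H^2=L\cdot B$, together with a map $N_{B/M}\to\pi_*N$ that is an isomorphism at the generic point of $B$.
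\end{lemma}

\begin{proof}
By Proposition~\ref{prop:balanced}, there is a dense open set $U\subset M$, identified with an open set of $R_e$, whose curves have $T_X$ and $T_{\PP^4}$ balanced. These curves $C$ are free, so $T_{[C]}U=H^0(N_{C/X})$. Compactify the universal curve over $U$ to a smooth projective variety $\cC$, with morphisms $p\colon\cC\to M$ and $u\colon\cC\to X$, in such a way that $\cD=p^{-1}(M\setminus U)$, with its reduced structure, is a simple normal crossing divisor.

Put $S=p^{-1}(B)$, and let $\pi$ and $f$ be the restrictions of $p$ and $u$. By Bertini's theorem $S$ is smooth and transverse to every stratum of $\cD$. It is connected, since $p$ has connected fibers. The image of $f$ is a surface, and $H^2=L\cdot B$ because $L=p_*u^*(c_1(\cO_X(1))^2)$.

The divisor $\Psi=\cD\cap S$ is the reduced union of the fibers over $B\setminus U$. Transversality gives an exact sequence
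\[
0\to T_S(-\log\Psi)\to T_\cC(-\log\cD)|_S\to\pi^*N_{B/M}\to0 .
\]
The differential of $u$ maps the middle term to $f^*T_X$. So it induces a map
\begin{equation}\label{eq:normalmap}
N_{B/M}\to\pi_*\bigl(f^*T_X/T_S(-\log\Psi)\bigr).
\end{equation}
At a general point $[C]\in B$, the tangent line to $B$ is spanned by a nonzero section $v\in H^0(N_{C/X})$. There \eqref{eq:normalmap} is the natural map $H^0(N_{C/X})/\CC v\to H^0(N_{C/X}/\cO_Cv)$. This is an isomorphism because $H^1(\cO_C)=0$.

It remains to arrange condition (2) of Definition~\ref{def:ruled}. Suppose that $f$ contracts a $(-1)$-curve $E$ in a fiber. Let $\tau\colon S\to S'$ be its blowdown, write $f=f'\circ\tau$, and put $\Psi'=\tau_*\Psi$. The curve $E$ is a component of $\Psi$. It meets the other components in at most two points, because $\Psi'$ also has normal crossings. Hence $T_S(-\log\Psi)|_E$ is an extension of $\cO(1)$ or $\cO$ by $\cO$. The theorem on formal functions then gives $R^1\tau_*T_S(-\log\Psi)=0$. Moreover $\tau_*T_S(-\log\Psi)\subset T_{S'}(-\log\Psi')$, since the two sheaves agree away from a point and the second is locally free. We obtain a map
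\[
\tau_*\bigl(f^*T_X/T_S(-\log\Psi)\bigr)=f'^*T_X/\tau_*T_S(-\log\Psi)\to f'^*T_X/T_{S'}(-\log\Psi'),
\]
which is an isomorphism away from a point. Thus we may replace $S$ by $S'$, and this does not change $H^2$.

After finitely many such steps condition (2) holds. The divisor $\Psi$ still contains every singular fiber, so $T_S(-\log\Psi)\subset\Theta$. Composing \eqref{eq:normalmap} with the resulting quotient map to $\pi_*N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Since $N_{B/M}$ is locally free, the map of Lemma~\ref{lem:normal} is injective with torsion cokernel. Hence $\deg N_{B/M}\leq\deg\pi_*N$. By adjunction and Theorem~\ref{thm:surface},
\[
K_M\cdot B=2g-2-\deg N_{B/M}\geq2g-2-\deg\pi_*N\geq\varepsilon(e)H^2=\varepsilon(e)\,L\cdot B .\qedhere
\]
\end{proof}

\end{document}
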